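\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{thmX}{Theorem}
\renewcommand{\thethmX}{\Alph{thmX}}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{example}[proposition]{Example}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Free}{\mathrm{Free}^\infty}
\newcommand{\Cor}{\mathrm{Cor}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
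\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}

\title{The $h$-principle for free maps in critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A free map on an $m$-manifold $M$ needs a target of dimension at least $q_m=m(m+3)/2$.
We prove that, for every $m\ge2$, free maps satisfy the full $h$-principle in this critical dimension, also when $M$ is closed.
In particular, $\Free(M,\R^{q_m})\neq\emptyset$ if and only if $TM\oplus S^2TM$ is trivial, as it is for every stably parallelizable $M$.
The $h$-principle holds more generally for free maps of any order $k\ge2$ into any manifold with an affine connection.
The relation is not ample, and we replace the loops of convex integration by multiply periodic maps that we call correctors.
These are built from a resonance of three plane waves on $\bT^2$.
The same method shows that cross-free maps exist on $\bT^a\times\bT^b$ exactly when $a,b\ge2$.
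\end{abstract}

\section{Introduction}

In this article manifolds and maps are smooth, manifolds have no boundary, $M$ has dimension $m$, and $\bT^m=\R^m/2\pi\Z^m$.
A map $f\colon M\to\R^q$ is \emph{$k$-free} if its osculating matrix $\cD f$, whose columns are the derivatives $\partial^\alpha f$ with $1\le|\alpha|\le k$, is everywhere injective.
This forces $q$ to be at least the \emph{critical dimension}
\[
 q_{m,k}=\binom{m+k}{k}-1 .
\]
We write $\Free_k(M,\R^q)$ for the space of such maps.
When $k=2$ they are called \emph{free} and we drop the index $k$, so that $q_m=m(m+3)/2$.

By the work of Eliashberg and Gromov~\cite{EG71}, \cite[Section~1.1.4]{Gro86}, free maps obey the $h$-principle above the critical dimension, and also in the critical dimension on open manifolds.
The case of closed manifolds in critical dimension was left open, see \cite[Section~1.2]{Gro17} and \cite[Intrigue]{CEM24}.
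For a long time the only examples were spheres and real projective spaces, through the Veronese map.
The following ones were found recently.

\begin{thmX}[De Leo~\cite{DL26a,DL26b}, Trinh~\cite{Tri26}, 2026]\label{thm:known}
$\Free(M,\R^{q_m})\ne\emptyset$ when $M$ is a closed surface~\cite{DL26a}, a torus of any dimension~\cite{DL26a,DL26b}, or one of $\RP^3\times\bS^1$ and $\bS^3\times\bS^1$~\cite{Tri26}.
\end{thmX}

These examples come from an equivariant ansatz, from gluing and, for the tori of large dimension, from a product construction based on the \emph{cross-free} maps of~\cite{DL26b}.

Our main result is that \emph{for all $m\ge2$ and $k\ge2$, $k$-free maps satisfy the parametric, relative and $C^0$-dense $h$-principle in critical dimension, on every manifold $M$} (Theorem~\ref{thm:main}).
The target can be any manifold with an affine connection, and neither of the two inequalities can be dropped.
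For Euclidean targets and $k=2$ it follows (Theorem~\ref{thm:exist}) that
\[
 \Free(M,\R^{q_m})\neq\emptyset
 \quad\Longleftrightarrow\quad
 TM\oplus S^2TM\ \text{ is trivial}.
\]
When this condition holds, $\Free(M,\R^{q_m})$ has the weak homotopy type of $C^0(M,O_{q_m})$ and, if $M$ is closed, every map $M\to\R^{q_m}$ is a $C^1$-limit of free embeddings.
The condition is met by all stably parallelizable manifolds, for instance by Lie groups, products of spheres and orientable $3$-manifolds.
We also obtain a criterion for the existence of cross-free maps (Theorem~\ref{thm:cross}), which settles the case $\bT^2\times\bT^3$ left open in~\cite{DL26b}.
The proofs do not use Theorem~\ref{thm:known}.

We follow the scheme of Gromov's convex integration~\cite[Section~2.4]{Gro86}: the derivatives are adjusted one direction at a time by adding fast oscillations, which we write in closed form as in~\cite{The22}.
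The usual hypothesis of ampleness fails here.
Indeed, in critical dimension, once all the other columns of an invertible osculating matrix are fixed, the column $\partial_1^kf$ ranges over two disjoint half-spaces.
The same happens in every direction, so there are no good directions to which one could restrict, as is done for other relations in~\cite{MP21}.
We use instead oscillations that depend on several variables.
What makes this useful is a phenomenon known in the calculus of variations.
Ball, Currie and Olver~\cite{BCO81} observed that $\det(f_{xx},f_{xy},f_{yy})$, for $f\colon\R^2\to\R^3$, is affine along each single plane wave and yet is not a null Lagrangian.
A related interaction of three waves underlies \v{S}ver\'ak's counterexample~\cite{Sve92}.
These are statements about averages. In Section~\ref{sec:cor} we turn such an interaction into a pointwise inequality, and then into a family of oscillations that can be switched on continuously.

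\section{Free maps on arbitrary manifolds}\label{sec:main}

\paragraph{Correctors.}
By a \emph{system} of order $k$ we mean a list $H=(H_1,\dots,H_N)$ of linearly independent differential operators on $\R^m$, homogeneous of order $k$ and with constant real coefficients.
The \emph{full system} consists of all the $\partial^\alpha$ with $|\alpha|=k$; it has $N=q_{m,k}-q_{m,k-1}$.
If $g$ takes values in column vectors, $Hg$ is the matrix with columns $H_1g,\dots,H_Ng$.
We denote by $\sigma(\xi)=(\sigma_1(\xi),\dots,\sigma_N(\xi))$ the row vector of the symbols, so that, for every curve $\gamma$,
\begin{equation}\label{eq:wave}
 H\bigl(\gamma(\xi\cdot\theta)\bigr)=\gamma^{(k)}(\xi\cdot\theta)\,\sigma(\xi).
\end{equation}
If $g(x,\theta)$ is smooth and periodic in $\theta$, then by the chain rule $g_\lambda(x)=\lambda^{-k}g(x,\lambda x)$ satisfies, as $\lambda\to\infty$,
\begin{equation}\label{eq:twoscale}
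 \partial^\alpha g_\lambda=O(\lambda^{-1})\ \text{ for }|\alpha|<k,
 \qquad
 Hg_\lambda(x)=(H_\theta\, g)(x,\lambda x)+O(\lambda^{-1}).
\end{equation}
Here $H_\theta$ acts on $\theta$ only. The errors are uniform when $x$, and any further parameters, range in compact sets.

\begin{definition}
Let $\xi\in\Z^m$ and $R>0$. A {\bf corrector} in the direction $\xi$ with range $R$ is a smooth map
\[
 \phi\colon\R^N\times\bT^m\to\R^N,\qquad(\eta,\theta)\mapsto\phi_\eta(\theta),
\]
such that $\phi_0=0$ and
\[
 \det\bigl(I+\eta\,\sigma(\xi)+H\phi_\eta(\theta)\bigr)>0
 \qquad\text{for all }|\eta|\le R,\ \theta\in\bT^m .
\]
The set of these maps is denoted by $\Cor_H(\xi,R)$.
\end{definition}

\begin{example}
Since $\det(I+\eta\,\sigma(\xi))=1+\sigma(\xi)\eta$, the zero map is a corrector as long as $R\,|\sigma(\xi)|<1$.
\end{example}

For larger $R$, a corrector has to keep the determinant of a periodic matrix positive while the mean value of this matrix becomes singular. This is not always possible.

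\begin{proposition}\label{prop:none}
Let $H$ be the full system and assume that $m=1$ or $k=1$. If $R\,|\sigma(\xi)|\ge1$, then $\Cor_H(\xi,R)=\emptyset$.
\end{proposition}

\begin{proof}
Take $|\eta|\le R$ with $\sigma(\xi)\eta=-1$. For every $\phi_\eta\colon\bT^m\to\R^N$, the mean of $\det(I+\eta\,\sigma(\xi)+H\phi_\eta)$ equals $\det(I+\eta\,\sigma(\xi))=0$.
For $m=1$ this is because $N=1$. For $k=1$ it is because, by Stokes' theorem, all minors of the Jacobian matrix of $\phi_\eta$ have zero mean.
\end{proof}

The obstruction disappears as soon as the system contains the following three operators in two variables $(x,y)$:
\begin{equation}\label{eq:XYZ}
 X=\partial_x^k,\qquad Y=\partial_y^k,\qquad Z=\partial_x^{k-1}\partial_y,\qquad k\ge2 .
\end{equation}

\begin{definition}
A system $H$ of order $k\ge2$, with $N\ge3$, is {\bf admissible} if there is a Lie group homomorphism $\varpi\colon\bT^m\to\bT^2$ such that, for every function $u$ on $\bT^2$,
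\[
 H_1(u\circ\varpi)=(Xu)\circ\varpi,\qquad
 H_2(u\circ\varpi)=(Yu)\circ\varpi,\qquad
 H_3(u\circ\varpi)=(Zu)\circ\varpi .
\]
\end{definition}

For $m,k\ge2$ the full system, suitably ordered, is admissible, with $\varpi(\theta)=(\theta_1,\theta_2)$.

\begin{proposition}\label{prop:cor}
Let $H$ be admissible and let $\xi\in\Z^m$ satisfy $\sigma_3(\xi)\ne0$. Then $\Cor_H(\xi,R)\neq\emptyset$ for every $R>0$.
\end{proposition}

The proof is given in Section~\ref{sec:cor}, and it does not depend on the rest of the present section.
Notice that the proposition provides enough directions:
\begin{equation}\label{eq:basis}
 \text{there are }\xi^1,\dots,\xi^N\in\Z^m\text{ with }\sigma_3(\xi^i)\ne0\text{ such that the }\sigma(\xi^i)\text{ form a basis of }\R^N.
\end{equation}
Otherwise, for some column vector $c\neq0$, the product of the two nonzero polynomials $\sigma_3(\xi)$ and $\sigma(\xi)c$ would vanish on $\Z^m$.

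\paragraph{Formal solutions.}
Let $W$ be a $q$-manifold with an affine connection.
A map $f\colon M\to W$ is $k$-free at $x$ if the map $\exp_{f(x)}^{-1}\circ f$, with values in the vector space $T_{f(x)}W$, is $k$-free at $x$.
For $W=\R^q$ this is the previous definition, and for $k=2$ it is the usual definition in terms of (symmetrized) covariant derivatives.
The condition defines an open set $\cR_k\subset J^k(M,W)$, and $\cR_1$ is the relation of immersions.

Let $\pi\colon J^k(M,W)\to J^{k-1}(M,W)$ be the projection, and let $H$ be the full system of order $k$.
In coordinates on $M$ and $W$, a $k$-jet $z$ consists of $\pi z$ and of the $q\times N$ matrix $z_\tp$ of its derivatives of order $k$; thus $(j^kf)_\tp=Hf$.
The differential of $\exp_w^{-1}$ at $w$ is the identity. Hence, by the chain rule, $z\in\cR_k$ if and only if a matrix of the form
\begin{equation}\label{eq:osc}
 \cD z=\bigl(\,B(\pi z)\ \big|\ z_\tp+\Gamma(\pi z)\,\bigr)
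\end{equation}
is injective. Here $B$ and $\Gamma$ are smooth and $B$ is the osculating matrix of order $k-1$. In linear coordinates on $W=\R^q$ one has $\Gamma=0$.

A {\bf formal solution} is a smooth section $F\colon M\to\cR_k$. We denote by $f\colon M\to W$ its underlying map.
It is {\bf holonomic} if $F=j^kf$ and {\bf semi-holonomic} if $\pi F=j^{k-1}f$.
We work with families $F(p,x)$, where $p$ ranges in a closed ball $P$ of any dimension $\ge0$ and all $x$-derivatives are continuous in $(p,x)$. Jets are always taken in $x$.
Homotopies are taken smooth in the time $t$, and concatenations are reparametrized accordingly.

\begin{definition}
The relation $\cR_k$ satisfies the {\bf full $h$-principle} if the following holds.
Let $M_0\subset M$ be closed, let $F$ be a family of formal solutions that is holonomic near $K=(\partial P\times M)\cup(P\times M_0)$, and let $\cU\subset P\times M\times W$ be an open neighbourhood of the graph of $f$.
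Then there is a homotopy $F^t$, $t\in[0,1]$, of families of formal solutions such that $F^0=F$, the family $F^1$ is holonomic, $F^t=F$ near $K$, and the graph of every $f^t$ lies in $\cU$.
\end{definition}

This implies that $f\mapsto j^kf$ is a weak homotopy equivalence from $k$-free maps to formal solutions, both with the weak $C^\infty$ topology.
The only $h$-principle that we take from the literature is the classical one for immersions.

\begin{thmX}[Smale--Hirsch~\cite{Hir59}; see~\cite{Gro86,CEM24}]\label{thm:SH}
If $\dim W>\dim M$, then $\cR_1$ satisfies the full $h$-principle.
\end{thmX}

\paragraph{Removing the defect.}
In coordinates on $M$ and $W$, the {\bf defect} of a semi-holonomic $F$ is the $q\times N$ matrix
\[
 \Delta F=F_\tp-Hf .
\]
It vanishes exactly at the points where $F=j^kf$, so its zero set does not depend on the coordinates.
Correctors allow us to change the defect by a term of rank one and of arbitrary size.

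\begin{lemma}[Correction lemma]\label{lem:correction}
Let $m,k\ge2$, let $F$ be a semi-holonomic family of formal solutions, and let $\cV\subset P\times J^{k-1}(M,W)$ be an open neighbourhood of the graph of $\pi F$.
Let $U\subset M$ and $V\subset W$ be coordinate domains and let $E\subset P\times U$ be compact, with $f(E)\subset V$.
Let $\zeta\colon P\times M\to\R^q$ be a family of maps supported in $E$ and let $\xi\in\Z^m$ satisfy $\sigma_3(\xi)\ne0$.
Then there is a homotopy $F^t$ of semi-holonomic families of formal solutions, with $F^0=F$, such that:
\begin{enumerate}
\item $F^t=F$ outside $\supp\zeta$;
\item the graph of $\pi F^t$ lies in $\cV$, and $f^t(E)\subset V$;
\item $\Delta F^t=\Delta F+t\,\zeta\,\sigma(\xi)$ on $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in coordinates on the open neighbourhood $(P\times U)\cap f^{-1}(V)$ of $E$. Write $\sigma=\sigma(\xi)$ and $\cD F=(B\,|\,A)$, as in~\eqref{eq:osc}.
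Since this matrix is injective, there is a unique decomposition
\[
 \zeta=A\eta+Bb+\nu
\]
with $\nu$ orthogonal in $\R^q$ to the columns of $(B\,|\,A)$.
The families $\eta,b,\nu$ are smooth in $x$ and vanish wherever $\zeta$ does.
Take $R>\max|\eta|$ and, by Proposition~\ref{prop:cor}, a corrector $\phi\in\Cor_H(\xi,R)$. For large $\lambda$ set
\[
 f^t(p,x)=f(p,x)+\lambda^{-k}A(p,x)\,\phi_{t\eta(p,x)}(\lambda x),
\]
and define $F^t$ by
\[
 \pi F^t=j^{k-1}f^t,\qquad F^t_\tp=Hf^t+\Delta F+t\,\zeta\sigma .
\]
Because $\phi_0=0$, we have $F^t=F$ for $t=0$ and also outside $\supp\zeta$. So $F^t$ extends by $F$ to all of $P\times M$, and (1) and (3) hold.
By~\eqref{eq:twoscale}, $\pi F^t=\pi F+O(\lambda^{-1})$ uniformly on $[0,1]\times E$, which gives (2).

It remains to check that $F^t$ takes values in $\cR_k$ on $E$. By~\eqref{eq:twoscale} and~\eqref{eq:osc},
\[
 \cD F^t=\bigl(\,B\ \big|\ AG+t(Bb+\nu)\sigma\,\bigr)+O(\lambda^{-1}),
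 \qquad G=I+t\eta\,\sigma+H\phi_{t\eta}(\theta),
\]
evaluated at $\theta=\lambda x$.
Regard the leading term as a function of the independent variables $(t,p,x,\theta)\in[0,1]\times E\times\bT^m$.
Its orthogonal projection onto the column space of $(B\,|\,A)$ is
\[
 (B\,|\,A)\begin{pmatrix}I&t\,b\,\sigma\\0&G\end{pmatrix},
\]
which is injective because $\det G>0$.
Thus the leading term ranges in a compact set of injective matrices that does not depend on $\lambda$. Hence $\cD F^t$ is injective for $\lambda$ large.
\end{proof}

\begin{lemma}[Top order]\label{lem:top}
Let $m,k\ge2$ and let $F$ and $\cV$ be as in Lemma~\ref{lem:correction}.
Then $F$ is homotopic to a holonomic family through semi-holonomic families of formal solutions $F^t$, with the graph of $\pi F^t$ in $\cV$.
The homotopy is constant on every open subset of $P\times M$ on which $F$ is holonomic.
\end{lemma}

\begin{proof}
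Choose smooth functions $\chi_1,\chi_2,\dots$ on $P\times M$, with compact supports $E_j$, and coordinate domains $U_j\subset M$, $V_j\subset W$, so that the $E_j$ form a locally finite family, the sets $\{\chi_j=1\}$ cover $P\times M$, $E_j\subset P\times U_j$ and $f(E_j)\subset V_j$.
By local finiteness we may shrink $\cV$ so that all the inclusions $f(E_j)\subset V_j$ persist as long as the graph of $\pi F$ stays in $\cV$.

We modify $F$ in stages. At stage $j$ we use the coordinates of $U_j$ and $V_j$ and, by~\eqref{eq:basis}, we write
\[
 -\chi_j\,\Delta F=\sum_{i=1}^N\zeta_i\,\sigma(\xi^i),
\]
where $F$ is the current family. Each $\zeta_i$ vanishes wherever $\chi_j\Delta F$ does.
We apply Lemma~\ref{lem:correction} with $(\zeta_1,\xi^1),\dots,(\zeta_N,\xi^N)$, one after the other.
Nothing changes outside $E_j$, nor on any open set where $F$ was holonomic. On $E_j$ the defect becomes $(1-\chi_j)\Delta F$.
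Hence the zero set of the defect does not decrease, and after stage $j$ it contains $\{\chi_j=1\}$.

Run stage $j$ during the time interval $[1-2^{1-j},1-2^{-j}]$.
Every point has a neighbourhood affected by finitely many stages only, so the homotopy extends to $t=1$, where the defect vanishes everywhere.
\end{proof}

\begin{theorem}\label{thm:main}
Let $m\ge2$ and $k\ge2$. Let $M$ be any $m$-manifold and let $W$ be a manifold with an affine connection and $\dim W\ge q_{m,k}$.
Then the relation $\cR_k$ of $k$-free maps $M\to W$ satisfies the full $h$-principle.
\end{theorem}

\begin{proof}
We first check that $\pi\colon\cR_k\to\cR_{k-1}$ is a fibre bundle.
Near a point of $\cR_{k-1}$, complete the columns of $B$ to a smooth invertible $q\times q$ matrix $\widetilde B$.
Then $z\mapsto\widetilde B^{-1}(z_\tp+\Gamma)$ identifies each fibre with the set of $q\times N$ matrices whose last $q-q_{m,k-1}$ rows form a matrix of rank $N$.
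The transition maps belong to the Lie group of the affine transformations that preserve this set.
Fix a connection with this structure group. Parallel transport lifts homotopies from $\cR_{k-1}$ to $\cR_k$, and it lifts constant paths to constant paths.

Now we argue by induction on $k$. Let $F,K,\cU$ be as in the definition of the full $h$-principle.
The family $\pi F$ consists of formal solutions of $\cR_{k-1}$ and is holonomic near $K$.
The relation $\cR_{k-1}$ satisfies the full $h$-principle, by Theorem~\ref{thm:SH} if $k=2$ and by the inductive hypothesis if $k>2$.
So $\pi F$ can be deformed to a holonomic family, with no change near $K$ and with the graphs of the underlying maps in $\cU$.
Lifting this homotopy, we deform $F$ to a semi-holonomic family that agrees with $F$ near $K$.
We conclude by Lemma~\ref{lem:top}, taking as $\cV$ the preimage of $\cU$.
\end{proof}

\begin{remark}
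In agreement with Proposition~\ref{prop:none}, neither $k\ge2$ nor $m\ge2$ can be dropped.
For $k=1$, the torus $\bT^m$ has formal immersions into $\R^m$ but no genuine ones.
For $m=1$ and $k=2$, a constant frame gives a formal solution on $\bS^1$, with target $\R^2$, of rotation number zero, while a closed plane curve with nowhere vanishing curvature has nonzero rotation number.
\end{remark}

\paragraph{Euclidean targets.}
Let $T^{(k)}M$ be the vector bundle whose fibre at $x$ is dual to the space of $k$-jets at $x$ of functions vanishing at $x$.
The $\partial^\alpha$ with $1\le|\alpha|\le k$ form a local frame of it. Splitting the filtration by the order, we get
\begin{equation}\label{eq:Tk}
 T^{(k)}M\cong TM\oplus S^2TM\oplus\dots\oplus S^kTM,
 \qquad
 \R\oplus T^{(k)}M\cong S^k(\R\oplus TM).
\end{equation}
We will use the standard fact that, over an $m$-manifold, stably isomorphic vector bundles of the same rank $>m$ are isomorphic.

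\begin{theorem}\label{thm:exist}
Let $m,k\ge2$ and $q=q_{m,k}$. Then $\Free_k(M,\R^q)\ne\emptyset$ if and only if $T^{(k)}M$ is trivial.
This is the case for every stably parallelizable $M$. Moreover, when $T^{(k)}M$ is trivial:
\begin{enumerate}
\item $\Free_k(M,\R^q)$ is weakly homotopy equivalent to $C^0(M,O_q)$;
\item if $M$ is closed, $k$-free embeddings are $C^{k-1}$-dense in $C^\infty(M,\R^q)$.
\end{enumerate}
\end{theorem}

\begin{proof}
A formal solution is the same as a map $M\to\R^q$ together with a trivialization of $T^{(k)}M$.
The maps form a contractible space, and the trivializations, if there are any, form a copy of $C^\infty(M,GL_q)$.
So the criterion and (1) follow from Theorem~\ref{thm:main}.
If $M$ is stably parallelizable, then $\R\oplus TM$ is trivial. By~\eqref{eq:Tk}, $T^{(k)}M$ is stably trivial, and so it is trivial because $q>m$.

For (2), notice that $N=\binom{m+k-1}{k}>m$ and $q\ge2m+1$.
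The non-injective $q\times q_{m,k-1}$ matrices have codimension $N+1$.
Hence, by the theorems of Thom and Whitney, $(k-1)$-free embeddings are dense in $C^\infty(M,\R^q)$.
Let $f$ be one of them and let $\nu$ be the orthogonal complement in $M\times\R^q$ of the image of $T^{(k-1)}M$.
Both $T^{(k-1)}M\oplus\nu$ and $T^{(k-1)}M\oplus S^kTM$ are trivial, so $S^kTM$ and $\nu$ are stably isomorphic. Having rank $N>m$, they are isomorphic.
An isomorphism extends $j^{k-1}f$ to a semi-holonomic formal solution of $\cR_k$.
Lemma~\ref{lem:top} now gives $k$-free maps arbitrarily $C^{k-1}$-close to $f$, and those close enough are embeddings.
\end{proof}

\begin{example}
The path components of $\Free(\bT^m,\R^{q_m})$, $m\ge2$, correspond to the homotopy classes of maps $\bT^m\to O_{q_m}$.
For $m=2$ there are exactly eight, since $\pi_1SO_5=\Z/2$ and $\pi_2SO_5=0$.
For $m\ge3$ there are infinitely many, since compositions $\bT^m\to\bT^3\to\bS^3\to SO_{q_m}$ induce infinitely many different maps on real cohomology in degree three.
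\end{example}

In low dimensions the criterion takes the following form.

\begin{corollary}\label{cor:low}
Let $M$ be closed and connected, with $2\le m\le4$. Then $\Free(M,\R^{q_m})\ne\emptyset$ exactly in the following cases:
\begin{enumerate}
\item $m=2$;
\item $m=3$ and $M$ is orientable;
\item $m=4$, $w_2(M)=0$, and $M$ is either non-orientable or of signature zero.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $L=T^{(2)}M$ and $w_i=w_i(M)$. By~\eqref{eq:Tk} and the splitting principle, $w(L)=\prod_{i<j}(1+t_i+t_j)$, where $t_0,\dots,t_m$ are the Stiefel--Whitney roots of $\R\oplus TM$. Thus
\[
 w_1(L)=m\,w_1,\qquad w_2(L)=\tbinom m2w_1^2+(m-1)w_2 .
\]
For $m=2$ both classes vanish, because $w_2=w_1^2$, and so $L$ is trivial.
For $m=3$ we need $w_1=0$, and orientable $3$-manifolds are parallelizable.

For $m=4$ we need $w_2=0$. Then $L$ is spin, and the only obstruction to its triviality is the class $\frac12p_1(L)\in H^4(M;\Z)$, which reduces modulo $2$ to $w_4(L)$.
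If $M$ is orientable, this group is $\Z$ and the splitting principle gives $p_1(L)=7p_1(M)$, which vanishes exactly when the signature does.
If $M$ is not orientable, reduction modulo $2$ is injective on $H^4(M;\Z)=\Z/2$.
Wu's formulas give $w_3=0$ and $w_4=w_1^4$, so $w_4(L)=c\,w_1^4$ with $c\in\Z/2$ independent of $M$.
The manifold $\RP^4$ has $w_2=0$ and $w_1^4\ne0$, and it carries the Veronese free map. Hence $c=0$.
\end{proof}

Case (1) is De Leo's theorem on surfaces. Case (2) answers a question of~\cite{Tri26}: $\bS^2\times\bS^1$ has free maps into $\R^9$, while $\RP^2\times\bS^1$ has none.

\begin{corollary}
Let $M$ be closed, with $m\ge2$ and $TM\oplus S^2TM$ trivial.
The metrics induced by free embeddings $M\to\R^{q_m}$ form a $C^\infty$-open and $C^0$-dense subset of the space of Riemannian metrics on $M$.
\end{corollary}

\begin{proof}
Openness is Nash's perturbation theorem~\cite{Nas56}: the map sending $f$ to its induced metric is $C^\infty$-open at free maps.
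Since $q_m\ge2m+1$, every metric is induced by a $C^1$ embedding into $\R^{q_m}$~\cite{Nas54}. By Theorem~\ref{thm:exist}(2), this embedding is a $C^1$-limit of free embeddings.
\end{proof}

\paragraph{Cross-free maps.}
Let $M_1$ and $M_2$ have dimensions $a$ and $b$.
Following~\cite{DL26b}, a map $h\colon M_1\times M_2\to\R^{ab}$ is cross-free if its mixed Hessian, which is a bundle map $TM_1\otimes TM_2\to\R^{ab}$ over $M_1\times M_2$, is invertible on each fibre.
It is shown there that such maps exist on $\bT^2\times\bT^2$ and $\bT^3\times\bT^4$, that their existence is additive in each factor, and that there are none on $\bT^a\times\bT^1$.

\begin{theorem}\label{thm:cross}
Let $a,b\ge2$. Then $M_1\times M_2$ has a cross-free map if and only if $TM_1\otimes TM_2$ is trivial.
In particular, $\bT^a\times\bT^b$ has a cross-free map for all $a,b\ge2$.
\end{theorem}

\begin{proof}
The condition is clearly necessary.
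In product coordinates the mixed Hessian is $Hh$, where $H$ is the system of the $N=ab$ operators $\partial_{x_i}\partial_{y_j}$. This system is admissible, with
\[
 H_1=\partial_{x_1}\partial_{y_1},\quad H_2=\partial_{x_2}\partial_{y_2},\quad H_3=\partial_{x_1}\partial_{y_2},\qquad
 \varpi=(x_1+y_1,\,x_2+y_2).
\]
Consider pairs $(h,A)$, where $h$ is any map to $\R^{ab}$ and $A$ is a trivialization of $TM_1\otimes TM_2$, and call $\Delta=A-Hh$ the defect of the pair.
Let $\zeta$ be an $\R^{ab}$-valued map with compact support in a product chart and let $\xi\in\Z^{a+b}$ satisfy $\sigma_3(\xi)\ne0$.
Put $\eta=A^{-1}\zeta$, take $\phi\in\Cor_H(\xi,R)$ with $R>\max|\eta|$, and set
\[
 h'=h+\lambda^{-2}A\,\phi_\eta(\lambda x,\lambda y),\qquad A'=Hh'+\Delta+\zeta\,\sigma(\xi).
\]
The pair is unchanged outside $\supp\zeta$. By~\eqref{eq:twoscale},
\[
 A'=A\bigl(I+\eta\,\sigma(\xi)+(H\phi_\eta)(\lambda x,\lambda y)\bigr)+O(\lambda^{-1}),
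\]
so $A'$ is a trivialization for large $\lambda$. The new defect is $\Delta+\zeta\,\sigma(\xi)$.
By~\eqref{eq:basis}, $N$ such steps replace $\Delta$ by $(1-\chi)\Delta$, for any function $\chi$ with compact support in a product chart.
Start from $h=0$ and any $A$, and use a locally finite sequence of functions $\chi_j$ such that the sets $\{\chi_j=1\}$ cover $M_1\times M_2$.
The resulting pair has zero defect, so its first entry is cross-free.
\end{proof}

\section{$\Cor_H(\xi,R)$ is not empty}\label{sec:cor}

\subsection*{Trigonometric preliminaries}

In this section $k\ge2$, the operators $X,Y,Z$ are those in~\eqref{eq:XYZ}, and $\langle\cdot\rangle$ denotes the mean value over $\bT^2$.
For functions $u,v,w$ on $\bT^2$ we set
\[
 D(u,v,w)=\det\begin{pmatrix}1+Xu&Yu&Zu\\ Xv&1+Yv&Zv\\ Xw&Yw&Zw\end{pmatrix}.
\]
The mean value of this matrix is the singular matrix $\operatorname{diag}(1,1,0)$. Our first aim is to make $D$ positive everywhere.
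Expanding in the first two rows, we find
\begin{equation}\label{eq:expand}
 D(u,v,w)=Zw+D_2(u,v,w)+D_3(u,v,w),
\end{equation}
where
\[
 D_2=(Xu\,Zw-Zu\,Xw)+(Yv\,Zw-Zv\,Yw),
 \qquad
 D_3=\det\begin{pmatrix}Xu&Yu&Zu\\ Xv&Yv&Zv\\ Xw&Yw&Zw\end{pmatrix}.
\]
Integration by parts gives $\langle Xu\,Zw\rangle=(-1)^k\langle w\,XZu\rangle=\langle Zu\,Xw\rangle$, and similarly for the second bracket. Hence
\begin{equation}\label{eq:null}
 \langle D_2(u,v,w)\rangle=0\qquad\text{for all }u,v,w .
\end{equation}

We perturb the triple $(0,0,w_0)$, where
\[
 w_0=\cos\bigl(x-\tfrac{k\pi}2\bigr)+\cos\bigl(y-\tfrac{k\pi}2\bigr),
 \qquad (Xw_0,Yw_0,Zw_0)=(\cos x,\cos y,0).
\]
At this triple $D$ vanishes, and its linearization is
\[
 \Lambda(u,v,w)=Zw+D_2(u,v,w_0)=Zw-\cos x\;Zu-\cos y\;Zv .
\]
Let $\cT$ be the space of real trigonometric polynomials all of whose frequencies $(n_1,n_2)$ satisfy $n_1n_2\neq0$.
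The operator $Z$ multiplies $e^{i(n_1x+n_2y)}$ by $i^kn_1^{k-1}n_2$, so it maps $\cT$ bijectively onto itself.

\begin{lemma}\label{lem:onto}
Every real trigonometric polynomial with zero mean equals $\Lambda(u,v,w)$ for some $u,v,w\in\cT$.
\end{lemma}

\begin{proof}
Write the polynomial as $g(x)+h(y)+r(x,y)$, where $g$ and $h$ have zero mean and $r\in\cT$. The right-hand sides of
\[
 Zu=-2h(y)\cos x,\qquad Zv=-2g(x)\cos y,\qquad Zw=r-h(y)\cos2x-g(x)\cos2y
\]
belong to $\cT$, so these equations have solutions in $\cT$.
Since $2\cos^2x-\cos2x=1$, and likewise for $y$, we get $\Lambda(u,v,w)=g+h+r$.
\end{proof}

\subsection*{A resonance of three waves}

\begin{lemma}\label{lem:key}
There are trigonometric polynomials $u,v,w$ such that, at every point of $\bT^2$,
\[
 D(u,v,w)>0
 \qquad\text{and}\qquad
 \delta_\tau:=\det\begin{pmatrix}1+\tau Xu&\tau Yu\\ \tau Xv&1+\tau Yv\end{pmatrix}>0\quad\text{for all }\tau\in[0,1].
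\]
\end{lemma}

\begin{proof}
Let
\[
 u_1=\cos\bigl(2x+2y-\tfrac{k\pi}2\bigr),\qquad v_1=\cos\bigl(3x+2y-\tfrac{k\pi}2\bigr).
\]
Their frequencies differ by $(1,0)$, which is a frequency of $w_0$. We have
\begin{align*}
 (Xu_1,Yu_1,Zu_1)&=\bigl(2^k,\ 2^k,\ 2^k\bigr)\cos(2x+2y),\\
 (Xv_1,Yv_1,Zv_1)&=\bigl(3^k,\ 2^k,\ 2\cdot3^{k-1}\bigr)\cos(3x+2y).
\end{align*}
The function $\cos x\,Zu_1+\cos y\,Zv_1$ has frequencies $\pm(1,2)$, $\pm(3,2)$, $\pm(3,1)$ and $\pm(3,3)$, so it lies in $\cT$. Hence there is $w_1\in\cT$ with
\begin{equation}\label{eq:first}
 \Lambda(u_1,v_1,w_1)=0 .
\end{equation}
Next, expanding $D_3$ along its last row,
\[
 D_3(u_1,v_1,w_0)=2^k\cos(2x+2y)\cos(3x+2y)\,\Bigl[\bigl(2\cdot3^{k-1}-2^k\bigr)\cos x+3^{k-1}\cos y\Bigr].
\]
Since $\cos(2x+2y)\cos(3x+2y)=\frac12\cos x+\frac12\cos(5x+4y)$, the mean of this function is
\[
 c=2^{k-2}\bigl(2\cdot3^{k-1}-2^k\bigr)=6^{k-1}-4^{k-1}>0 .
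\]
By~\eqref{eq:null}, the trigonometric polynomial $\rho=D_2(u_1,v_1,w_1)+D_3(u_1,v_1,w_0)$ also has mean $c$.
By Lemma~\ref{lem:onto} there are $u_2,v_2,w_2\in\cT$ with
\begin{equation}\label{eq:second}
 \Lambda(u_2,v_2,w_2)=c-\rho .
\end{equation}
Now set
\[
 u=\varepsilon u_1+\varepsilon^2u_2,\qquad v=\varepsilon v_1+\varepsilon^2v_2,\qquad w=w_0+\varepsilon w_1+\varepsilon^2w_2 .
\]
The term $D_2$ is linear in the pair $(u,v)$ and linear in $w$, and $D_3$ is trilinear. So \eqref{eq:expand}, \eqref{eq:first} and~\eqref{eq:second} give, uniformly on $\bT^2$,
\[
 D(u,v,w)=\varepsilon\,\Lambda(u_1,v_1,w_1)+\varepsilon^2\bigl(\Lambda(u_2,v_2,w_2)+\rho\bigr)+O(\varepsilon^3)=c\,\varepsilon^2+O(\varepsilon^3).
\]
Also $\delta_\tau=1+O(\varepsilon)$ uniformly on $[0,1]\times\bT^2$. Any sufficiently small $\varepsilon>0$ proves the lemma.
\end{proof}

\subsection*{Correctors along a line}

From now on $H$ is an admissible system and $e_1,\dots,e_N$ is the standard basis of $\R^N$.
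We regard functions on $\bT^2$ as functions on $\bT^m$, by composing them with $\varpi$.
We first treat vectors $\eta$ parallel to $e_3$.
As in the removal of singularities of~\cite{EG71}, we use the fact that the determinant is affine in each single component of the map.

\begin{lemma}\label{lem:line}
For every row vector $\sigma\in\R^N$ and every $S>0$ there is a smooth map $\psi\colon\R\times\bT^m\to\R^N$, $(s,\theta)\mapsto\psi_s(\theta)$, such that $\psi_0=0$ and
\[
 \det\bigl(I+s\,e_3\sigma+H\psi_s(\theta)\bigr)>0\qquad\text{for all }|s|\le S,\ \theta\in\bT^m .
\]
\end{lemma}

\begin{proof}
Let $u,v,w$ be as in Lemma~\ref{lem:key}. We look for $\psi$ in the form
\[
 \psi_s=\tau(s)\,(u\,e_1+v\,e_2)+\kappa(s)\,w\,e_3,
\]
with smooth functions $\tau\colon\R\to[0,1]$ and $\kappa\colon\R\to[0,\infty)$.
All the rows of $I+s\,e_3\sigma+H\psi_s$ after the third are those of the identity. So its determinant equals that of its upper left block
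\[
 \begin{pmatrix}
 1+\tau Xu&\tau Yu&\tau Zu\\
 \tau Xv&1+\tau Yv&\tau Zv\\
 s\sigma_1+\kappa Xw&s\sigma_2+\kappa Yw&1+s\sigma_3+\kappa Zw
 \end{pmatrix}.
\]
By linearity in the last row, this determinant is
\begin{equation}\label{eq:three}
 \delta_\tau+s\,\ell_\tau+\kappa\,D(\tau u,\tau v,w),
\end{equation}
where $\ell_\tau(\theta)$ is continuous on $[0,1]\times\bT^m$ and does not involve $s$ or $\kappa$.
By compactness there are $s_0>0$ and $\kappa_0>0$ such that, everywhere on $\bT^m$,
\[
 \delta_\tau+s\,\ell_\tau>0\quad\text{for }|s|\le2s_0,\ \tau\in[0,1],
 \qquad\text{and}\qquad
 \kappa_0\,D(u,v,w)>S\,|\ell_1| .
\]
Choose $\tau$ with $\tau(0)=0$ and $\tau(s)=1$ for $|s|\ge s_0$. Choose $\kappa$ with $\kappa(s)=0$ for $|s|\le s_0$ and $\kappa(s)=\kappa_0$ for $|s|\ge2s_0$.
Then $\psi_0=0$. The last term of~\eqref{eq:three} is never negative, because $\tau=1$ wherever $\kappa\neq0$.
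Hence~\eqref{eq:three} is positive for $|s|\le2s_0$ by the choice of $s_0$, and for $2s_0\le|s|\le S$ by the choice of $\kappa_0$.
\end{proof}

\subsection*{An element of $\Cor_H(\xi,R)$}

A general $\eta$ is the sum of a multiple of $e_3$ and of a vector that, taken alone, leaves the determinant unchanged.
One more oscillation, in the direction $\xi$, makes the two summands act on disjoint parts of the torus.

\begin{proof}[Proof of Proposition~\ref{prop:cor}]
Write $\sigma=\sigma(\xi)$. Since $\sigma_3\ne0$, every $\eta\in\R^N$ decomposes as
\[
 \eta=s\,e_3+\eta',\qquad s=\frac{\sigma\eta}{\sigma_3},\qquad\sigma\eta'=0,
\]
with $s$ and $\eta'$ linear in $\eta$.
Fix smooth $2\pi$-periodic functions $\beta_1,\beta_2$ with disjoint supports and mean value one.
As $\beta_i-1$ has zero mean, there is a smooth $2\pi$-periodic function $\gamma_i$ with $\gamma_i^{(k)}=\beta_i-1$.
Let $\psi$ be given by Lemma~\ref{lem:line} for $\sigma$ and $S=R\,|\sigma|\max|\beta_1|/|\sigma_3|$.
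For a positive integer $\mu$, define
\[
 \phi_\eta(\theta)=\gamma_1(z)\,s\,e_3+\gamma_2(z)\,\eta'+\mu^{-k}\,\psi_{\beta_1(z)s}(\mu\theta),
 \qquad z=\xi\cdot\theta .
\]
This is a smooth map on $\R^N\times\bT^m$, because $\xi$ and $\mu$ are integral, and $\phi_0=0$.
By~\eqref{eq:wave} and~\eqref{eq:twoscale}, uniformly for $|\eta|\le R$ and $\theta\in\bT^m$,
\[
 I+\eta\,\sigma+H\phi_\eta(\theta)=G(\eta,\,\xi\cdot\theta,\,\mu\theta)+O(\mu^{-1}),
\]
where
\[
 G(\eta,z,\omega)=I+\beta_2(z)\,\eta'\sigma+\beta_1(z)\,s\,e_3\sigma+\bigl(H\psi_{\beta_1(z)s}\bigr)(\omega).
\]
If $\beta_1(z)=0$, then $G=I+\beta_2(z)\,\eta'\sigma$, whose determinant is $1+\beta_2(z)\,\sigma\eta'=1$.
If $\beta_1(z)\ne0$, then $\beta_2(z)=0$ and $|\beta_1(z)s|\le S$, so $\det G>0$ by Lemma~\ref{lem:line}.
Thus $\det G>0$ on the compact set $\{|\eta|\le R\}\times\bT^1\times\bT^m$. Since $G$ is continuous and does not depend on $\mu$, we conclude that $\phi\in\Cor_H(\xi,R)$ for $\mu$ large enough.
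\end{proof}

\end{document}
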